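\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[theorem]{Problem}

\begin{document}

\title{Residually finite 1-related groups with few linear images}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The torsion-free 1-related group $\la a,t\mid au=ua^2ua\ra$, where
$u=a^{a^t}$, is residually finite, yet $a$ has finite order in each of its
linear representations. In particular, its torsion-free linear images are
cyclic. We deduce from the construction that residually finite 1-related
groups need not be conjugacy separable, need not be Grothendieck rigid, and
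are not determined by their finite quotients.
\end{abstract}

\section{Groups with few linear images}

Let $B=\la a,c\mid aca\iv=c^2\ra$, and let $u=ca^{-2}$. For $k\ge1$ consider
the HNN extensions
$$H=\la B,b\mid bab\iv=u\ra,\qquad G_k=\la H,t\mid ta^kt\iv=b\ra .$$
These groups are torsion-free. Eliminating $c=ua^2$, and then $b$, shows that
they are 1-related:
$$H=\la a,b\mid au=ua^2ua\ra,\qquad G_k=\la a,t\mid au=ua^2ua\ra,$$
where $u$ stands for $bab\iv$, and in the second presentation $b$ stands for
$ta^kt\iv$. With the convention $x^y=yxy\iv$, the group in the abstract is
$G_1$. A group is called {\em linear} if it embeds in $\GL_d(K)$ for some $d$
and some field $K$.

Dru\c tu and Sapir \cite{DS} found the first residually finite 1-related group
that is not linear, namely $\la a,t\mid t^2at^{-2}=a^2\ra$. It is residually
finite by a theorem of Borisov and Sapir \cite{BS}. It is not linear because it
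contains one of the groups
\begin{equation}\label{wehr}
\la x,y,s\mid sxs\iv=x^q,\ sys\iv=y^r\ra,\qquad |q|,|r|\ge2,
\end{equation}
whose non-linearity is due to Wehrfritz \cite{W}. Other residually finite
non-linear groups have been found since, among hyperbolic groups \cite{TT} and
among doubles of lattices \cite{DT}. For 1-related groups, however, we know of
no earlier example that does not rest on (\ref{wehr}). According to the recent
preprints \cite{O1,O2}, which we do not use, a 1-related group without
Baumslag--Solitar subgroups is hyperbolic and virtually special, hence linear.

The group of Dru\c tu and Sapir still has interesting linear images. For
instance, sending $a$ to $x\mapsto x+1$ and $t$ to $x\mapsto\sqrt2\,x$ maps it
onto a non-abelian torsion-free linear group. We show in Theorem \ref{main}
that $G_k$ is residually finite, but that no linear representation is faithful
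even on the cyclic subgroup $\la a\ra$, and that all torsion-free linear images
of $G_k$ are cyclic. The last statement cannot be improved, since every
infinite 1-related group maps onto $\Z$. In Section \ref{s2} we show that $G_k$
contains none of the groups (\ref{wehr}), and we answer two questions about
finite quotients of 1-related groups.

Our presentations are modelled on those of Higman \cite{Hi}, Baumslag \cite{Ba}
and Brunner \cite{Br}. Replacing $u=ca^{-2}$ by $a^2$ in the definition of $H$
gives Higman's chain of two Baumslag--Solitar groups, which is not residually
finite. The point of the factor $c$ is that $ca^{-2}$ is not conjugate to
$a^{-2}$ in $B$, although eigenvalues cannot tell these elements apart.

The only deep result that we need is the following.

\begin{proposition}[Agol \cite{Ag}, Theorem 1.1; Haglund and Wise \cite{HW}]
\label{agol}
A hyperbolic group acting properly and cocompactly on a {\rm CAT(0)} cube
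complex has a subgroup of finite index that embeds in a right-angled Artin
group. In particular, it is residually finite.
\end{proposition}

We identify $B$ with the group of maps $x\mapsto 2^ix+z$ of $\Q$, where
$i\in\Z$ and $z\in\Z[1/2]$, so that $a(x)=2x$, $c(x)=x+1$ and $u(x)=x/4+1$. We
call $2^i$ the {\em slope} of such a map. The elements of slope $1$ are the
translations, and each of them is conjugate to a power of $c$. A map of slope
$2^i$ fixing $4/3$ has $z=\frac43(1-2^i)$, and this number is in $\Z[1/2]$
exactly when $i$ is even. Hence:

\begin{itemize}
\item[(B1)] The subgroups $\la a\ra$ and $\la u\ra$ are the stabilizers in $B$
of $0$ and $4/3$. These two points lie in different orbits, and a non-trivial
element of $B$ fixes at most one point.
\end{itemize}

For odd $n\ge3$, both $2$ and $3$ are units in the ring $\Z/(2^n-1)$. Let
$B(n)$ be the finite group of maps $x\mapsto 2^ix+z$ of this ring. It is a
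quotient of $B$. We usually denote an element and its homomorphic images by the
same letter.

\begin{itemize}
\item[(B2)] In $B(n)$ the elements $a,u$ have order $n$, and
$\la a\ra\cap\la u\ra=1$. If an element of $B$ lies outside one of the
subgroups $\la a\ra$, $\la u\ra$, $\{1\}$, then so does its image in $B(n)$,
for all large odd $n$.
\end{itemize}
Indeed, $a$ and $u$ fix $0$ and $4/3$ respectively, and their slopes have
multiplicative order $n$. A map fixing both $0$ and the unit $4/3$ is trivial.
The last statement follows from (B1), because a non-zero element of $\Z[1/6]$
is non-zero modulo $2^n-1$ for large odd $n$.

A matrix is called {\em quasi-unipotent} if all its eigenvalues are roots of
unity. The next lemma is well known. Elements that are quasi-unipotent in every
representation have been exploited in other groups by Button \cite{Bu} and
Douba \cite{Do}.

\begin{lemma}\label{qu}
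Let $x,y\in\GL_d(K)$ satisfy $yx^my\iv=x^{mq}$, where $m\ge1$ and $|q|\ge2$.
Then $x$ is quasi-unipotent. If $y$ is also quasi-unipotent, then $x$ has
finite order.
\end{lemma}

\proof The map $\lambda\mapsto\lambda^q$ permutes the eigenvalues of $x^m$, so
they are roots of unity. Replacing $m$ by a multiple, we may assume that $x^m$
is unipotent. In positive characteristic, $x$ then has finite order. In
characteristic $0$, the matrix $X=\log x^m$ satisfies $yXy\iv=qX$. If $y$ is
quasi-unipotent, then the eigenvalues of the operator $Z\mapsto yZy\iv$ are
roots of unity. Hence $X=0$ and $x^m=1$.
\endproof

\begin{lemma}\label{rep}
In every linear representation of $H$, the matrix $a$ is quasi-unipotent and
$c$ has finite order. If $b$ is quasi-unipotent, then $a$ has finite order too.
\end{lemma}

\proof We may assume that the field is algebraically closed. By Lemma \ref{qu},
$c$ is quasi-unipotent, and so is the image of every translation. By the
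Lie--Kolchin--Mal'cev theorem, the solvable linear group $\la a,c\ra$ has a
triangularizable subgroup of finite index. So for some $N\ge1$ the matrices
$a^N$ and $u^N$ are upper triangular in a common basis. Let $\lambda_j$ and
$\mu_j$ be their diagonal entries.

The element $u^Na^{2N}$ of $B$ is a translation, so each $\mu_j\lambda_j^2$ is
a root of unity. Since $u^N=ba^Nb\iv$, we have $\mu_j=\lambda_{\sigma(j)}$ for
some permutation $\sigma$. Thus $\lambda_{\sigma(j)}=\lambda_j^{-2}$ modulo
roots of unity. If $\sigma$ has order $r$, it follows that
$\lambda_j^{(-2)^r-1}$ is a root of unity for every $j$. Therefore $a$ is
quasi-unipotent.

Lemma \ref{qu}, applied to $aca\iv=c^2$, now shows that $c$ has finite order,
say $m$. Then $a$ normalizes the finite group $\la c\ra$, so we can choose
$M\ge1$ such that $a^M$ commutes with $c$. Since $u^M\in\la c\ra a^{-2M}$, we
obtain
$$ba^{Mm}b\iv=u^{Mm}=a^{-2Mm}.$$
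The last statement follows from another application of Lemma \ref{qu}.
\endproof

Fix $k\ge1$. We call $n$ {\em admissible} if $n\ge5$ and $n$ is prime to $2k$.
For such $n$, take copies $B_i(n)$ of $B(n)$, $i\in\Z/n$, and let $a_i,u_i$ be
the copies of $a,u$. Let $P(n)$ be the quotient of the free product of the
groups $B_i(n)$ by the relations
$$a_{i+k}=u_i,\qquad i\in\Z/n .$$
Joining each $i$ to $i+k$ turns $\Z/n$ into a single cycle. For
$I\subseteq\Z/n$, define $P_I(n)$ in the same way, using only the copies with
$i\in I$ and the relations with $i,i+k\in I$. If $I$ is proper and non-empty,
we call its connected components {\em arcs}, and those of its complement
{\em gaps}. In this case $P_I(n)$ is the free product of the groups of its
arcs, each of which is an iterated amalgam of copies of $B(n)$.

The residual finiteness of negatively curved polygons of finite groups was
first studied by Wise \cite{Wi}. We derive the case that we need from
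Proposition \ref{agol}.

\begin{lemma}\label{poly}
Let $n$ be admissible.
\begin{enumerate}
\item[\rm(i)] The group $P(n)$ is residually finite.
\item[\rm(ii)] Let $I\subset\Z/n$ be proper and non-empty. If each of its arcs
and gaps has at least two elements, then the natural map $P_I(n)\to P(n)$ is
injective.
\end{enumerate}
\end{lemma}

\proof (i) By (B2), $P(n)$ is the direct limit of an $n$-gon of groups with
vertex groups $B(n)$, cyclic edge groups of order $n$, and trivial face group.
Give the $n$-gon the metric of a regular right-angled hyperbolic polygon. The
link of a vertex in the local development is the bipartite coset graph of
$B(n)$ with respect to $\la a\ra$ and $\la u\ra$. It has no double edges, since
$\la a\ra\cap\la u\ra=1$. So its girth is at least $4$, and the link condition
holds. A polygon of groups satisfying this condition is developable, and its
simply connected development is CAT$(-1)$ \cite[II.12.28--29]{BH}. The group
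$P(n)$ acts properly and cocompactly on this complex, so it is hyperbolic.

Cut each polygon into $n$ squares by joining its centre to the midpoints of its
sides. The links of the old vertices do not change. The link of a centre is an
$n$-cycle, and the link of a midpoint is a complete bipartite graph. All links
have girth at least $4$, so we get a CAT(0) square complex, and Proposition
\ref{agol} applies.

(ii) Let $J=\{p,p+k,\dots,q\}$ be an arc with at least two elements. We claim
that $a_p$ and $u_q$ generate the free product $\Z/n*\Z/n$ in $P_J(n)$. This
group is the amalgam of $B_p(n)$ and $P_{J\setminus\{p\}}(n)$ over
$\la u_p\ra=\la a_{p+k}\ra$. So it suffices to check that $\la a_p\ra$ and
$\la u_q\ra$ meet the amalgamated subgroup trivially. This is (B2) for $a_p$,
and also for $u_q$ if $q=p+k$. If $q\ne p+k$, then
$B_{p+k}(n)\cap B_q(n)\subseteq\la u_{p+k}\ra$, and we use (B2) again.

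Now let $J=\{p,\dots,q\}$ be a gap of $I$. Then $P_{I\cup J}(n)$ is obtained
from $P_I(n)*P_J(n)$ by adding the relations $u_{p-k}=a_p$ and $a_{q+k}=u_q$.
The indices $p-k$ and $q+k$ either lie in different arcs of $I$, or are the
last and the first element of the same arc. In both cases $u_{p-k}$ and
$a_{q+k}$ generate $\Z/n*\Z/n$ in $P_I(n)$. Hence $P_{I\cup J}(n)$ is an
amalgam of $P_I(n)$ and $P_J(n)$ over $\Z/n*\Z/n$, and it contains $P_I(n)$. It
remains to fill in the gaps one at a time.
\endproof

We can now prove the main result.

\begin{theorem}\label{main}
For every $k\ge1$, the 1-related group $G_k$ is residually finite. Its
generator $a$ has infinite order, but has finite order in every
finite-dimensional linear representation of $G_k$ over every field. In
particular, $G_k$ is not linear, and every homomorphism from $G_k$ to a
torsion-free linear group has cyclic image.
\end{theorem}

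\proof The element $a$ has infinite order because $B$ embeds in $G_k$. In any
linear representation, $a$ is quasi-unipotent by Lemma \ref{rep}, hence so is
$b=ta^kt\iv$. By the same lemma, $a$ has finite order. If the image is
torsion-free, then $a$ is killed and the image is generated by $t$.

To prove residual finiteness, put $y=tat\iv$, so that $b=y^k$. Then
$$G_k=\la L,t\mid tat\iv=y\ra,\qquad\mbox{where}\quad
L=\la B,y\mid y^kay^{-k}=u\ra .$$
We have $L=P\rtimes\la y\ra$, where $P$ is generated by the copies
$B_i=y^iBy^{-i}$ of $B$, $i\in\Z$, subject to the relations $a_{i+k}=u_i$. For
admissible $n$, let $L(n)=P(n)\rtimes\la y\ra$, where $y$ now has order $n$ and
shifts the indices by $1$. There is a natural homomorphism $L\to L(n)$.

We claim that {\em if $g\in L$ lies outside $\la a\ra$, or outside $\la y\ra$,
then so does its image in $L(n)$ for all large admissible $n$.}

Write $g=py^j$ with $p\in P$. Choose $R\ge k$ such that $p$ lies in the
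subgroup $P_I$ generated by the $B_i$ with $i\in I=\{-R,\dots,R\}$. This
subgroup is a free product of $k$ iterated amalgams, one for each residue class
modulo $k$. So it is the fundamental group of a finite tree of groups with
vertex groups $B_i$, whose edge groups are trivial or of the form
$\la u_i\ra=\la a_{i+k}\ra$.

For $n>2R+2k$ we can regard $I$ as a subset of $\Z/n$. Its arcs are the $k$
classes just mentioned, and all its arcs and gaps have at least two elements.
Thus $P_I(n)$ is given by the same tree of groups with $B$ replaced by $B(n)$,
and it embeds in $P(n)$ by Lemma \ref{poly}(ii).

Represent $p$ by a reduced word based at the vertex $0$. Being reduced means
that certain of its finitely many syllables lie outside $\la a_i\ra$,
$\la u_i\ra$ or $\{1\}$. By (B2), the word stays reduced in $P_I(n)$ for large
$n$. So if $p\notin B_0$, its image is not in $B_0(n)$. If $p\in B_0$, then
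(B2) applies to $p$ itself. In both cases the conditions $p\ne1$ and
$p\notin\la a\ra$ persist in $P(n)$ for large $n$. This proves the claim for
$\la y\ra$, and also for $\la a\ra$ when $j=0$. If $j\ne0$ and $n>|j|$, then
the image of $g$ is not even in $P(n)$. The claim is proved.

By Lemma \ref{poly}(ii), $B_0(n)$ embeds in $P(n)$, so $a$ and $y$ both have
order $n$ in $L(n)$. Hence we can form the HNN extension
$$G(n)=\la L(n),t\mid tat\iv=y\ra,$$
which is a quotient of $G_k$. Let $1\ne g\in G_k$. If $g\in L$, then $g$ lies
outside $\la a\ra$ or outside $\la y\ra$, so it survives in $G(n)$ for large
admissible $n$. If $g\notin L$, then by the claim a reduced form of $g$ stays
reduced in $G(n)$ for large admissible $n$, and $g$ survives by Britton's
lemma.

Finally, $L(n)$ is residually finite by Lemma \ref{poly}(i). An HNN extension
of a residually finite group with finite associated subgroups is residually
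finite \cite{BT}. So each $G(n)$ is residually finite, and therefore so is
$G_k$.
\endproof

The subgroup $H$ is also residually finite, and it is not linear by Lemma
\ref{rep}. Proposition \ref{agol} is not needed for $H$: by (B2) and Britton's
lemma, each non-trivial element of $H$ survives in one of the virtually free
groups $\la B(n),b\mid bab\iv=u\ra$.

Our argument depends on the subgroup $B$. So it says nothing about the problem,
posed in \cite{DS}, of whether free-by-cyclic groups are linear. It also leaves
the following question open.

\begin{prob}
Is there a non-linear residually finite 1-related group in which no non-trivial
element $x$ is conjugate to $x^q$ with $|q|\ge2$?
\end{prob}

\section{Subgroups and finite quotients}\label{s2}

Let $S$ be the Bass--Serre tree of $H$ as an HNN extension of $B$, and let $T$
be that of $G_k$ as an HNN extension of $H$. The edges of $T$ at the vertex $H$
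correspond to the cosets $h\la a^k\ra$ and $h\la b\ra$, $h\in H$. Accordingly,
every edge of $T$ has an {\em $a$-end} and a {\em $b$-end}. Recall that a
subgroup $A$ is {\em malnormal} if $A\cap gAg\iv=1$ for all $g\notin A$.

\begin{lemma}\label{tree}
\begin{enumerate}
\item[\rm(i)] A non-trivial element of $H$ fixes at most one edge of $S$.
\item[\rm(ii)] The subgroups $\la a\ra$ and $\la b\ra$ are malnormal in $H$,
and no non-trivial power of $b$ is conjugate in $H$ into $B$.
\item[\rm(iii)] If a non-trivial element of $G_k$ fixes an edge of $T$, then it
fixes no other edge at the $b$-end of that edge.
\item[\rm(iv)] If $g\in G_k$ and $B\cap gBg\iv\ne1$, then $g\in H$. In
particular, $\la a\ra$ is malnormal in $G_k$.
\end{enumerate}
\end{lemma}

\proof (i) By (B1), the edges of $S$ at the vertex $B$ correspond
$B$-equivariantly to the points in the orbits of $0$ and $4/3$. So a
non-trivial element cannot fix two adjacent edges. Its fixed set is a subtree,
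and (i) follows.

(ii) The subgroup $\la a\ra$ is an edge stabilizer, so it is malnormal by (i).
The element $b$ acts on $S$ hyperbolically with translation length $1$, so its
non-trivial powers are not conjugate into $B$. If $gb^ig\iv=b^j$ with $i\ne0$,
then $i=j$, by the exponent sum in $b$. Hence $g$ acts on the axis of $b$ as a
translation. Some $gb^l$ fixes this axis pointwise, and $gb^l=1$ by (i).

(iii) This follows from (ii) and the description of the edges at the vertex
$H$.

(iv) Let $1\ne x\in B\cap gBg\iv$, and suppose that $g\notin H$. Then $x$ fixes
the path in $T$ from $H$ to $gH$. By (ii), the first edge of this path has its
$a$-end at $H$. By (iii), the path stops at the $b$-end of this edge. Thus
$g\iv xg\in B$ is conjugate in $H$ into $\la b\ra$, which contradicts (ii).
\endproof

The next proposition shows that the non-linearity of $H$ and $G_k$ does not
come from the groups (\ref{wehr}).

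\begin{proposition}\label{sub}
Let $x,s\in G_k$ satisfy $x\ne1$ and $sxs\iv=x^q$, where $|q|\ge2$. Then
$\la x,s\ra$ is conjugate into $B$. Moreover, $G_k$ contains neither $\Z^2$ nor
any of the groups {\rm(\ref{wehr})}.
\end{proposition}

\proof Since $x$ and $x^q$ have the same translation length, $x$ fixes a vertex
of $T$. It fixes no edge, for otherwise some $a^i\ne1$ would be conjugate to
$a^{iq}$, contrary to Lemma \ref{tree}(iv). So $x$ has a unique fixed vertex
$v$. The unique fixed vertex of $x^q$ is $sv$, and $x^q$ fixes $v$. Hence
$sv=v$, and after a conjugation $\la x,s\ra\le H$. The same argument in $S$
conjugates $\la x,s\ra$ into $B$. Note that $x$ then becomes a translation and
$s$ has slope $q$, so $q>1$.

Suppose that also $sys\iv=y^r$, where $y\ne1$ and $|r|\ge2$. We may assume that
$x,s\in B$ and $g\iv yg,\ g\iv sg\in B$ for some $g\in G_k$. Both $s$ and
$g\iv sg$ have slope greater than $1$. By Lemma \ref{tree}(iv), $g\in H$. If
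$g\notin B$, then the vertices $B$ and $gB$ of $S$ are adjacent by Lemma
\ref{tree}(i), so $g\in Bb^{\pm1}B$. In that case $s$ and $g\iv sg$ are
conjugate in $B$ to $a^i$ and $u^i$, in some order, for some $i$. But the slopes
$2^i$ and $4^{-i}$ cannot both exceed $1$. So $g\in B$, and $x,y$ are commuting
translations. In the groups (\ref{wehr}), on the other hand, $x$ and $y$ do not
commute.

Finally, let $\Z^2\le G_k$. By Lemma \ref{tree}(iii), no non-trivial element
fixes a line in $T$ pointwise. If $\Z^2$ contained a hyperbolic element, it
would act faithfully by translations on the axis of that element, which is
impossible. So all its elements are elliptic, and it fixes a vertex of $T$.
Repeating the argument in $S$, we conjugate $\Z^2$ into $B$. This is a
contradiction, because an abelian subgroup of $B$ either consists of
translations or embeds in $\Z$ by the slope.
\endproof

We turn to finite quotients. The next lemma applies to all finite images of $H$
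and $G_k$ and, by Theorem \ref{main}, to all linear images of $G_k$. We shall
use the following identity in $B$:
\begin{equation}\label{id}
c^{4w}a^{-2}c^{-4w}=c^{3w}a^{-2},\qquad w\in\Z .
\end{equation}

\begin{lemma}\label{fin}
Let $Q$ be a quotient of $H$ in which $a$ has finite order. Then the order of
$c$ in $Q$ is finite and prime to $30$, and $a$ is conjugate to $a^{-2}$ in
$Q$.
\end{lemma}

\proof Let $n$ be the order of $a$. Then the order $m$ of $c$ divides $2^n-1$.
So $\la c\ra$ is a normal subgroup of odd order in the finite group
$\la a,c\ra$, and factoring it out does not change the $2$-parts of orders of
elements. The elements $a$ and $u$ have the same order, while $u=a^{-2}$ modulo
$\la c\ra$. Hence $n$ is odd. Since $2$ has even order modulo $3$ and modulo
$5$, the number $2^n-1$ is prime to $30$, and so is $m$.

Choose $w$ with $3w\equiv1\pmod m$. By (\ref{id}), $a^{-2}$ is conjugate in $Q$
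to $ca^{-2}=bab\iv$.
\endproof

Recall that a group is {\em conjugacy separable} if any two non-conjugate
elements remain non-conjugate in some finite quotient. Whether every residually
finite 1-related group has this property is recorded as an open question by
Tieudjo and Moldavanskii \cite{TM}.

A residually finite group is {\em Grothendieck rigid} if the inclusion of a
proper finitely generated subgroup never induces an isomorphism of profinite
completions. Finitely presented groups without this property were constructed
by Bridson and Grunewald \cite{BG}. Linton and Nyberg-Brodda
\cite[Problem 2.7.8]{LN} ask for a proof that all residually finite 1-related
groups are Grothendieck rigid.

Parts (i) and (ii) of the next theorem settle both questions in the negative.
Part (iii) should be compared with \cite{BMT}, where 1-related groups with the
same finite quotients are obtained at the cost of residual finiteness, and with
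the finite families of free-by-cyclic groups in \cite{NB}.

\begin{theorem}\label{prof}
\begin{enumerate}
\item[\rm(i)] The residually finite 1-related groups $H$ and $G_k$ are not
conjugacy separable.
\item[\rm(ii)] The group $H$ has a proper subgroup, isomorphic to $H$, whose
inclusion induces an isomorphism of profinite completions.
\item[\rm(iii)] The groups $G_1,G_4,G_{16},\dots$ are pairwise non-isomorphic,
but they have the same finite images and the same linear images. In particular,
their profinite completions are isomorphic.
\end{enumerate}
\end{theorem}

\proof (i) By Lemma \ref{fin}, $a$ and $a^{-2}$ are conjugate in every finite
quotient of $H$ or $G_k$. They are not conjugate in $H$ or in $G_k$, because
$\la a\ra$ is malnormal by Lemma \ref{tree}.

(ii) By (\ref{id}) with $w=-2$, we have $c^{-8}uc^8=c^{-5}a^{-2}$. So the
formulas
$$\psi(a)=a,\qquad\psi(c)=c^{-5},\qquad\psi(b)=c^{-8}b$$
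define an endomorphism of $H$. On $B$ it is the conjugation by the map
$x\mapsto-5x$. Thus it is injective on $B$, and $c\notin\psi(B)$. The group $H$
is also the HNN extension of $B$ with stable letter $\psi(b)$ and associated
subgroups $\psi(\la a\ra)$ and $\psi(\la u\ra)$. Since $\psi$ is injective on
$B$, it takes reduced words to reduced words. By Britton's lemma, $\psi$ is
injective and $\psi(H)\cap B=\psi(B)$. So $\psi(H)$ is a proper subgroup
isomorphic to $H$.

In any finite quotient of $H$, the element $c$ is a power of $c^{-5}$ by Lemma
\ref{fin}. Hence $\psi(H)$ maps onto that quotient. Therefore $\psi$ induces a
surjective endomorphism of the profinite completion of $H$. A continuous
surjective endomorphism of a finitely generated profinite group is an
isomorphism, and (ii) follows.

(iii) Let $Q$ be a finite or linear image of $G_k$. By Theorem \ref{main} and
Lemma \ref{fin}, the image of $H$ in $Q$ contains an element $h$ with
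$hah\iv=a^4$. Then $b=(th\iv)a^{4k}(th\iv)\iv$ in $Q$. Keeping the images of
$a,b,c$ and sending the stable letter to $th\iv$, we map $G_{4k}$ onto $Q$. In
the same way, using $th$, we see that each finite or linear image of $G_{4k}$
is an image of $G_k$. Finitely generated groups with the same finite images
have isomorphic profinite completions \cite{DFPR}.

It remains to show that the existence of an isomorphism
$\theta\colon G_k\to G_l$ implies $k=l$. By Proposition \ref{sub}, we may
assume that $\theta(B)\le B$. Applying the same proposition to $\theta\iv$, we
get $B\le\theta\iv(B)\le gBg\iv$ for some $g\in G_k$. By Lemma \ref{tree}(iv),
$g\in H$. Since $B$ fixes no edge of $S$, we have $g\in B$. So $\theta(B)=B$.
By Lemma \ref{tree}(iv) again, the elements $g$ with $B\cap gBg\iv\ne1$
generate $H$, as they include $a$, $c$ and $b$. Hence $\theta(H)=H$.

So it is enough to prove that $k$ is the largest finite value of the index
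$[\la g\ra:\la g\ra\cap H]$, $g\in G_k$. For $g=tat\iv$ this index is $k$, by
Britton's lemma. Now suppose that $g\notin H$ and $g^j\in H$ for some $j\ge1$.
Then $g$ is elliptic in $T$. Let $v$ be its fixed vertex closest to the vertex
$H$, and let $e$ be the first edge of the path from $v$ to $H$. The element
$g^j\ne1$ fixes this path, while $g$ does not fix $e$. Since $\la b\ra$ is
malnormal in $H$, the vertex $v$ cannot be the $b$-end of $e$. So it is the
$a$-end, and the malnormality of $\la a\ra$ shows that $g^k$ fixes $e$. By
Lemma \ref{tree}(iii) applied to $g^j$, the other end of $e$ is the vertex $H$.
Thus $g^k\in H$, and the index divides $k$.
\endproof

Every finitely generated linear group has, for some prime $p$, a subgroup of
finite index that is residually a finite $p$-group. We have not been able to
decide whether our groups share this property.

\begin{prob}
Is $G_1$ virtually residually a finite $p$-group for some prime $p$? Is this
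true of every residually finite 1-related group?
\end{prob}

\end{document}
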